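\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{facs}{Facts}[subsection]
\newtheorem{lem}[facs]{Lemma}
\newtheorem{prop}[facs]{Proposition}
\newtheorem{theo}[facs]{Theorem}
\newtheorem{coro}[facs]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[facs]{Definition}
\newtheorem{cons}[facs]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[facs]{Remark}

\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\rat}{{\rm rat}}
\newcommand{\geom}{{\rm geom}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\calO}{{\mathscr O}}
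\newcommand{\calC}{{\mathscr C}}
\newcommand{\calW}{{\mathscr W}}
\newcommand{\calX}{{\mathscr X}}
\newcommand{\frakb}{{\mathfrak b}}
\newcommand{\Pb}{{\mathbf P}}
\newcommand{\Kb}{{\overline K}}
\newcommand{\Vb}{{\overline V}}
\newcommand{\tw}{\widetilde w}

\renewcommand{\proofname}{\textup{\textbf{Proof}}}

\title[Rational reductions of an irrational fourfold]{On the rationality of the reductions\\ of an irrational fourfold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth projective family of fourfolds over an open subscheme of $\Spec\bbZ[t]$, a geometric fibre of which is rational exactly when the elliptic curve $y^2=x(x-1)(x+t^2)$ is supersingular. We also construct a fourfold over $\bbQ$ that is irrational over $\bbC$, but has $\bbF_p$-rational reduction at almost every prime~$p$. Both results rest on an irrationality criterion for fibrations in sextic del Pezzo surfaces, valid in characteristic zero and in every characteristic $p\geq7$.
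\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, projective, geometrically integral variety over~$\bbQ$. Having chosen an integral model, one may consider the sets
\begin{align*}
\Pi_\rat(X)&:=\{\,p\text{ good for }X\mid X_{\bbF_p}\text{ is rational over }\bbF_p\,\}\,,\\
\Pi_\geom(X)&:=\{\,p\text{ good for }X\mid X_{\overline\bbF_p}\text{ is rational over }\overline\bbF_p\,\}\,.
\end{align*}
Another model changes them by finitely many primes only. If $\dim X\leq2$ then a single prime in $\Pi_\geom(X)$ forces $X_\bbC$ to be rational, by semicontinuity and Castelnuovo's criterion. With fourfolds in mind, S.~Frei, B.~Hassett, and A.~V\'arilly-Alvarado \cite[\S1]{FHV} asked whether a geometrically irrational variety can have rational reduction at infinitely many primes, or even at a set of primes of positive density. The closest results we know of are the following.\smallskip

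\noindent
i) There are cubic fourfolds over number fields, of discriminants $8$ and $18$, that have rational reduction at a set of places of positive density \cite{FHV}. They are expected to be geometrically irrational. As far as we know, the recent theorems on cubic fourfolds \cite{KKPY,Gu} do not cover them.\smallskip

\noindent
ii) There are threefolds that are irrational over $\bbQ$ and rational modulo every odd prime \cite{FJ}. These are, however, rational over~$\bbC$.\smallskip

In this article, we answer both questions in the affirmative. Moreover, in our examples, we determine $\Pi_\geom(X)$ up to a finite set. The first result shows that this set need not be given by a Chebotarev condition.\medskip

\noindent
{\bf Theorem~A (Theorem \ref{ss} and Corollary \ref{sscor}).}
{\em There are a non-empty open subscheme $S\subset\Spec\bbZ[t]$ and a smooth projective family $\calX\to S$ of geometrically integral fourfolds having the following properties.\smallskip

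\noindent
{\rm a)} The fibre over a geometric point of $S$ is rational if and only if the elliptic curve $y^2=x(x-1)(x+t^2)$ is supersingular at that point.\smallskip

\noindent
{\rm b)} For all but finitely many $t\in\bbQ$, the fourfold $\calX_t$ is irrational over $\bbC$, while $\Pi_\geom(\calX_t)$ is infinite and of density zero.\smallskip

\noindent
{\rm c)} For all but finitely many primes $p$, the family $\calX_{\overline\bbF_p}\to S_{\overline\bbF_p}$ has at least one, but only finitely many rational fibres.}\medskip

Part c) shows that the rationality of smooth projective fourfolds is not deformation invariant over $\overline\bbF_p$. Over $\bbC$, this is a theorem of B.~Hassett, A.~Pirutka, and Yu.~Tschinkel \cite{HPT}. In their family, the rational fibres are dense, and irrationality is obtained for a very general fibre, which is not available over~$\overline\bbF_p$.

The second result lies at the other extreme.\medskip

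\noindent
{\bf Theorem~B (Theorem \ref{cofinite}).}
{\em There is a smooth, projective, geometrically integral fourfold $X$ over $\bbQ$ such that $X_\bbC$ is irrational and $\Pi_\rat(X)$ contains all but finitely many primes.}\medskip

Up to birational equivalence, the fourfolds are given by explicit equations. We make no claim about the stable rationality of the irrational ones.

\subsubsection*{The criterion for irrationality}\leavevmode

\noindent
Like the cubics of discriminant $18$ \cite{AHTV}, our fourfolds are fibred in del Pezzo surfaces of degree six over a rational surface. Such a fourfold is rational as soon as the fibration has a rational section. We need a converse. It has to apply to an individual variety, including one over~$\overline\bbF_p$, so we do not argue by degeneration.

A sextic del Pezzo surface $Z$ over a field $K$ geometrically carries three conic bundles. They define a cubic \'etale $K$-algebra~$L_Z$.\medskip

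\noindent
{\bf Theorem~C (Theorem \ref{crit}).}
{\em Let $k$ be an algebraically closed field of characteristic zero or $p\geq7$, $B$ a smooth projective surface over $k$, and $Z$ a sextic del Pezzo surface over $K=k(B)$. Assume that $L_Z$ is a field and that $Z$ has no closed point of odd degree. Let $\Delta\subset B$ be the sum of the curves along which the discriminant of $L_Z$ has odd order.

Suppose that $\Delta$ has multiplicity at most $144$ at every point and that a positive multiple of $144K_B+\Delta$ is linearly equivalent to an effective divisor. Then $K(Z)$ is not purely transcendental over~$k$.}\medskip

This is an analogue of V.\,G.~Sarkisov's criterion for conic bundles \cite{Sa}, which involves the divisor $4K_B+\Delta$. For rigidity theorems on other Fano fibre spaces, see \cite{Pu}. Note that Theorem~C makes no assumption on the singularities of a model of $Z$ over~$B$.

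The proof begins with the Noether--Fano method on the generic fibre. The divisors that do not dominate $B$ are then dealt with all at once, by a semipositivity inequality. We obtain it from the Cartier operator, in the spirit of E.~Viehweg \cite{Vi} and Zs.~Patakfalvi \cite{Pa}, and from an estimate for the basis type divisors of K.~Fujita and Y.~Odaka \cite{FO}. Semipositivity and basis type divisors were combined before by G.~Codogni and Zs.~Patakfalvi \cite{CP}, for another purpose. The curve $\Delta$ enters through a parity argument. The Galois group acts on the logarithmic volume form of $Z$ by the discriminant character of $L_Z$, and this forces a certain log discrepancy to be a non-integer, hence non-zero.

\subsubsection*{The origin of the sections}\leavevmode

\noindent
In our examples, a section exists exactly when a certain $2$-descent class on a quadratic twist of an elliptic curve $E$ comes from a point. Over a finite field, $E$ always has endomorphisms outside $\bbZ$, and these yield new points. The jump of the Picard rank plays the same role in \cite{FHV}. The difficulty in Theorem~B is that the new endomorphism varies with $p$, while the class is fixed. We overcome it using the matrices of trace zero, a device that also underlies the counterexample of P.~Jossen and A.~Perucca \cite{JP} on linear dependence in Mordell--Weil groups. The twists themselves are of the kind studied by K.~Rubin and A.~Silverberg \cite{RS}.

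\subsubsection*{Notation}\leavevmode

\noindent
i) An algebraic closure of a field $K$ is denoted by $\Kb$, and the square class of $a\in K^*$ by~$[a]$. Del Pezzo surfaces are smooth and geometrically connected.\smallskip

\noindent
ii) {\em Valuations.} Let $F$ be a function field over an algebraically closed field $k$. A {\em divisorial valuation\/} $w$ of $F$ is a positive rational multiple of the order $\ord_w$ along a prime divisor on a normal model. Its restriction to an intermediate field is trivial or divisorial. The {\em logarithmic order\/} of a non-zero differential form $\Omega$ of top degree is
$$\lambda_w(\Omega):=w(\varpi)\cdot(\ord_w\Omega+1)\,,$$
for $\varpi$ a uniformiser. It is unchanged when $w$ is prolonged to a tamely ramified finite extension.\smallskip

\noindent
iii) {\em The Cartier operator.} In characteristic $p$, and for $q$ a power of $p$, we write $\calC_q$ for the iterated Cartier operator on forms of top degree \cite[\S1.3]{BK}. It is additive and satisfies $\calC_q(h^q\Omega)=h\,\calC_q(\Omega)$. If $t_1,\ldots,t_n$ is a separating transcendence basis and $\Omega=\bigwedge_j dt_j/t_j$ then $\calC_q(t^I\Omega)$ equals $t^{I/q}\Omega$ if $q$ divides the multi-index $I$, and zero otherwise. On a smooth variety, $\calC_q$ preserves regular forms. Together with semilinearity, this yields
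\begin{equation}\label{cartier}
\lambda_w(\calC_q\Omega)\geq\lambda_w(\Omega)/q\,.
\end{equation}

\section{The criterion for irrationality}

\subsection{Sextic del Pezzo surfaces without points of odd degree}\leavevmode

\noindent
Let $Z$ be a sextic del Pezzo surface over an infinite field $K$ of characteristic $\neq2$. Over a separable closure, $Z$ is the blow-up of $\Pb^2$ in three points \cite{Co}. Its six lines form a hexagon $\partial$, which is an anticanonical divisor defined over $K$. We put $H:=-K_Z$ and
$$V_n:=H^0(Z,\calO(n\partial))\subset K(Z)\,.$$
Let $C_1,C_2,C_3$ be the geometric conic classes and $h,h'$ the pull-backs of a line under the two contractions to $\Pb^2$. One has $H=C_1+C_2+C_3=h+h'$. The Galois set $\{C_1,C_2,C_3\}$ defines the algebra~$L_Z$.

\begin{defi}
We call $Z$ {\em admissible\/} if $L_Z$ is a field and every closed point of $Z$ has even degree.
\end{defi}

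The next lemma is a case of the theory of links of V.\,A.~Iskovskikh \cite{Is}, cf.\ \cite{KY}. We include a proof, as $K$ need not be perfect.

\begin{lem}[Untwisting]\label{untwist}
Let $Z$ be admissible and $y_1,\ldots,y_4\in K(Z)$, not all in~$K$. After replacing $Z$ by a birationally equivalent admissible surface with the same algebra $L_Z$, the following is true.

There are an integer $\mu\geq1$ and $s_0,\ldots,s_4\in V_\mu$ such that $y_i=s_i/s_0$, the base ideal $\frakb\subset\calO_Z$ of the $s_i$ defines a finite scheme, and $\frakb$ has order at most $\mu$ at every closed point.
\end{lem}

\begin{proof}
{\em First step.} One has $\Pic Z=\bbZ H$.

\noindent
Since $L_Z$ is a field, some Galois automorphism acts on the hexagon with order three. Its invariants are $\bbZ h\oplus\bbZ h'$. If $h$ were Galois invariant then the line of class $h-C_1$ would be defined over $L_Z$, and $Z$ would have a point of odd degree. Thus, $h$ and $h'$ are conjugate.\smallskip

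\noindent
{\em Second step.} A minimal choice.

\noindent
On every admissible model, the linear system without fixed components defined by $1,y_1,\ldots,y_4$ therefore lies in $|\mu H|$, for some $\mu\geq1$. Among the admissible models with algebra $L_Z$, choose one for which $\mu$ is minimal.

Assume that $\frakb$ has order $m>\mu$ at a closed point $P$. Intersecting two general members gives $m^2\deg P\leq6\mu^2$. Hence, $\deg P$ is $2$ or $4$, and $P$ is separable. The blow-up $Y$ of $Z$ in $P$ is then smooth and of Picard rank two. Let $E$ be the exceptional divisor. The class $-K_Y=H-E$ lies strictly between the nef classes $H$ and $H-\frac m\mu E$. So it is ample, and $Y$ is a del Pezzo surface.

If $\deg P=4$ then $Y$ has degree two. Its Geiser involution sends $H$ to $5H-6E$. Composing $Y\to Z$ with this involution replaces $\mu$ by
$$\textstyle\frac16(\mu H-mE)(5H-6E)=5\mu-4m<\mu\,.$$
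If $\deg P=2$ then $h-E$ and $h'-E$ are the classes of two disjoint conjugate lines on~$Y$. Their contraction is a sextic del Pezzo surface $Z'$ with conic classes $H-C_i-E$. Thus, $L_{Z'}\cong L_Z$, and $Z'$ is admissible by the Lang--Nishimura lemma. Its anticanonical class is $2H-3E$, so that $\mu$ is replaced by $2\mu-m<\mu$. Both cases contradict minimality.
\end{proof}

\begin{lem}\label{discr}
Let $\mathfrak a$ be an ideal sheaf on a smooth surface over a field, of order at most $\mu$ at every closed point. Let $w=\ord_w$ be the valuation of an exceptional divisor over the surface and $k_w$ its discrepancy. Then $w(\mathfrak a)\leq\mu k_w$.
\end{lem}

\begin{proof}
Blowing up the centre of $w$ repeatedly, one reaches the divisor after finitely many steps. Let $E_j$ be the total transforms of the exceptional curves and $m_j$ the orders of the weak transforms of $\mathfrak a$ at the centres. Then $k_w=\sum_jw(E_j)$ and $w(\mathfrak a)=\sum_jm_jw(E_j)$. Finally, the sequence $(m_j)$ is non-increasing.
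\end{proof}

\subsection{A surjectivity property of the Cartier operator}\label{setting}\leavevmode

\noindent
In this subsection and the next, $k$ is algebraically closed of characteristic $p\geq7$, $K/k$ is a function field in two variables, and $Z$ is a sextic del Pezzo surface over $K$.

Let $K'$ be the splitting field of the six lines. It is Galois over $K$, of degree dividing~$12$. Over $K'$, the complement of $\partial$ is a split torus $\Spec R$, for $R=K'[x^{\pm1},y^{\pm1}]$. We choose the coordinates such that $\Vb_{\!n}:=V_n\otimes_K\Kb$ has the basis
$$x^iy^j\,,\qquad |i|,\,|j|,\,|i+j|\leq n\,.$$
Note that $\Vb_{\!m}\Vb_{\!n}=\Vb_{\!m+n}$, where products of spaces denote linear spans. The form $\omega:=\frac{dx}x\wedge\frac{dy}y$ has the divisor $-\partial$. For $q$ a power of $p$, define an operator on $\overline R:=\Kb[x^{\pm1},y^{\pm1}]$ by
$$\textstyle\psi\big(\sum c_{i,j}x^iy^j\big):=\sum c_{qi,qj}^{1/q}x^iy^j\,.$$
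On the surface $Z_\Kb$, one then has $\calC_q(g\omega)=\psi(g)\omega$.

We suppose that sections $s_0,\ldots,s_4\in V_\mu$ are given, subject to the condition below.\smallskip

\noindent
$(*)$ {\em The common zero scheme of $s_0$ and $s_1$ is finite and has length at most $3\mu^2$ at every point of $Z_\Kb$.}\smallskip

\noindent
Let $W\subset\Vb_{\!\mu}$ be the span of the $s_i$.

\begin{lem}\label{surj}
Let $m=2l$ be a positive even integer such that $3\mu^2l(l+1)<q^2$. Put $n:=10q-1-m\mu$. Then $\psi(W^m\Vb_{\!n})=\Vb_{\!9}$.
\end{lem}

\begin{proof}
Looking at exponents, one sees that $\psi(\Vb_{\!(r+1)q-1})\subset\Vb_{\!r}$, for every $r$. Put $n_0:=n-6q$. As $m\mu<2q$, one has $n_0\geq2q-2$.\smallskip

\noindent
{\em First step.} The space $W_0:=\psi(W^m\Vb_{\!n_0})\subset\Vb_{\!3}$ has no base point.

\noindent
Let $\calO$ be the local ring of $Z_\Kb$ at a closed point, with parameters $t_1,t_2$. Trivialise $\calO(\partial)$ there by means of an equation $\tau$ of $\partial$. Put $J:=(s_0,s_1)\subset\calO$ and $\Lambda:=\calO/(t_1^q,t_2^q)$. We claim that $J^m\Lambda\neq0$. This is a form of the inequality between multiplicity and $F$-pure threshold, cf.~\cite{TW}.

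Indeed, otherwise $J$ is a proper ideal and $J^l\Lambda$ is contained in its own annihilator. Since $\Lambda$ is Gorenstein of length $q^2$, the ideal $J^l\Lambda$ then has length at most $q^2/2$. But $J$ is generated by a regular sequence, so
$$\textstyle\frac{q^2}2\leq\operatorname{length}\calO/J^l=\frac{l(l+1)}2\operatorname{length}\calO/J\leq\frac{3\mu^2l(l+1)}2\,,$$
contrary to the assumption.

Hence, $J^m\Lambda$ contains the generator $(t_1t_2)^{q-1}$ of the socle. Moreover, $\Vb_{\!n_0}\to\Lambda$ is surjective, because $\partial$ is very ample and $n_0\geq2q-2$. There is therefore some $G\in W^m\Vb_{\!n_0}\subset\Vb_{\!4q-1}$ such that
$$G\omega=\tau^{-4q}\gamma\,dt_1\wedge dt_2\,,\qquad\gamma\equiv(t_1t_2)^{q-1}\bmod(t_1^q,t_2^q)\,.$$
Then $\psi(G)\omega$ is a unit times $\tau^{-4}dt_1\wedge dt_2$. I.e., $\psi(G)$ generates $\calO(3\partial)$ at the point.\smallskip

\noindent
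{\em Second step.} Conclusion.

\noindent
Three general elements of $W_0$ have no common zero. They yield an exact Koszul complex
$$0\longrightarrow\calO\longrightarrow\calO(3\partial)^3\longrightarrow\calO(6\partial)^3\longrightarrow\calO(9\partial)\longrightarrow0$$
on the toric surface $Z_\Kb$. As $H^1(\calO(3\partial))=H^2(\calO)=0$, one finds $\Vb_{\!9}=\Vb_{\!6}W_0$. The formula $g\,\psi(G)=\psi(g^qG)$ now gives the assertion.
\end{proof}

\subsection{The semipositivity inequality}\leavevmode

\noindent
Put $F':=K'(x,y)$, considered as a function field in four variables over $k$. For a non-zero $2$-form $\eta$ of $K'/k$, we read $\eta\wedge\omega$ as a $4$-form of $F'/k$.

\begin{defi}
Let $w$ be a divisorial valuation of $F'/k$ that is non-trivial on $K'$.\smallskip

\noindent
i) The {\em relative log discrepancy\/} of $w$ is
$$A(w):=\lambda_w(\eta\wedge\omega)-\lambda_{w|K'}(\eta)\,.$$
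It does not depend on $\eta$.\smallskip

\noindent
ii) Fix a prolongation of $w$ to $\Kb(x,y)$, again denoted by $w$. For $g\in\overline R$, put
$$\tw(g):=\sup\,\min_j w(c_jh_j)\,,$$
the supremum being taken over all representations $g=\sum_jc_jh_j$ with $c_j\in\Kb$ and $h_j\in R$.
\end{defi}

Directly from the definition, $\tw\leq w$, with equality for the elements $ch$, where $c\in\Kb$ and $h\in R$. Furthermore, $\tw(cg)=w(c)+\tw(g)$, as well as
$$\tw(g+g')\geq\min(\tw(g),\tw(g'))\quad\text{and}\quad\tw(gg')\geq\tw(g)+\tw(g')\,.$$
We work with $\tw$ because log discrepancies need not be preserved under inseparable or wildly ramified extensions of~$K'$.

\begin{lem}\label{psiineq}
For every $g\in\overline R$ and every $q$, one has
$$q\,\tw(\psi g)\geq\tw(g)-(q-1)A(w)\,.$$
In particular, $A(w)\geq0$.
\end{lem}

\begin{proof}
As $\psi(ch)=c^{1/q}\psi(h)$, it suffices to treat $g\in R$. Choose a uniformiser $t_1$ of $w|K'$ and a unit $t_2\in K'$ whose residue is a separating variable of the residue field. Take $\eta=\frac{dt_1}{t_1}\wedge\frac{dt_2}{t_2}$. Then $\lambda_{w|K'}(\eta)=0$, so $\Omega:=\eta\wedge\omega$ satisfies $\lambda_w(\Omega)=A(w)$.

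The monomials $t^I$, for $I\in\{0,\ldots,q-1\}^2$, form a basis of $K'$ over $K'^q$. Hence,
$$g=\sum_I\sum_{0\leq i,j<q}h_{I,i,j}^q\,t^Ix^iy^j\,,$$
for unique $h_{I,i,j}\in R$. Writing $h_I:=h_{I,0,0}$, one has
$$\textstyle\psi(g)=\sum_It^{I/q}h_I\quad\text{and}\quad\calC_q(t^{-I}g\,\Omega)=h_I\Omega\,,$$
where now $\calC_q$ is the Cartier operator of $F'/k$. Thus, (\ref{cartier}) shows that
$$q\,(w(h_I)+A(w))\geq w(g)-w(t^I)+A(w)\,.$$
This is the required bound for each summand $t^{I/q}h_I$. For the final claim, take $g=1$.
\end{proof}

The following estimate is proven by filtering along a conic and a point on it. This is the method of flags of H.~Abban and Z.~Zhuang \cite{AZ}, with Lemma~\ref{psiineq} in place of inversion of adjunction. Note that $\dim\Vb_{\!9}=271$.

\begin{lem}[Bases]\label{basis}
Let $g_1,\ldots,g_{271}$ be a basis of $\Vb_{\!9}$ and $\delta\in\Kb^*$ its determinant with respect to the monomials. Then
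$$\textstyle\sum_i\tw(g_i)\leq w(\delta)+8\cdot271\,A(w)\,.$$
\end{lem}

\begin{proof}
{\em First step.} Normalisations.

\noindent
Let $O\subset\Kb$ be the valuation ring of $w$. Its value group is $\bbQ$ and its residue field $\kappa$ is algebraically closed. Multiplying $x$ and $y$ by constants from $\Kb^*$ does not change $\psi$. Nor does it change $\delta$, since the exponents of the monomials add up to zero. So we may assume that $w(x)=w(y)=0$. Then $\tw\geq0$ on $O[x^{\pm1},y^{\pm1}]$.

The elements of this ring with $w>0$ form a prime ideal, which is the preimage of a prime ideal of $\kappa[x^{\pm1},y^{\pm1}]$. Rescaling by units, we may assume that the latter vanishes at $(1,1)$. Consequently, if the reduction $\bar g$ of $g\in O[x^{\pm1},y^{\pm1}]$ does not vanish at $(1,1)$ then $\tw(g)=w(g)=0$.

For $\bar g\neq0$, let $\nu(g)=(i,j)$ be the lexicographically smallest exponent in the expansion of $\bar g$ in powers of $x-1$ and $y-1$. One has $\nu(gg')=\nu(g)+\nu(g')$.\smallskip

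\noindent
{\em Second step.} If $\nu(g)=(i,j)$ and $c:=\max(i,j)>0$ then $\tw(g)\leq cA(w)$.

\noindent
Put $r:=\lfloor(q-1)/c\rfloor$ and $G:=g^r(x-1)^{q-1-ri}(y-1)^{q-1-rj}$. Then $\nu(G/xy)=(q-1,q-1)$. Computing $\calC_q(\overline G\omega)$ in the coordinates $x-1$, $y-1$, one sees that the reduction of $\psi(G)$ does not vanish at $(1,1)$. By Lemma~\ref{psiineq},
$$0=q\,\tw(\psi G)\geq r\,\tw(g)-(q-1)A(w)\,.$$
Now let $q$ tend to infinity.\smallskip

\noindent
{\em Third step.} The values of $\nu$ on $\Vb_{\!9}$.

\noindent
Let $g\in\Vb_{\!9}$ have coefficients in $O$ and $\nu(g)=(i,j)$. The coefficient of $y^l$ in $\bar g$ is a Laurent polynomial in $x$, the exponents of which lie in an interval of length $18-|l|$. It is divisible by $(x-1)^i$, so it vanishes unless $|l|\leq\min(9,18-i)$. Dividing by $(x-1)^i$ and putting $x=1$, one finds
$$0\leq i\leq18\quad\text{and}\quad0\leq j\leq2\min(9,18-i)\,.$$
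There are exactly $190+81=271$ such pairs. Their sum is
$$(855+1014,\ 1710+444)=(1869,2154)\,,$$
where we list the contributions of $i\leq9$ and $i>9$ separately.\smallskip

\noindent
{\em Fourth step.} Conclusion.

\noindent
Scaling the $g_i$ reduces us to showing that $w(\delta)\geq-8\cdot271A(w)$ whenever all $\tw(g_i)\geq0$. In that case, $\tw\geq0$ on $\Gamma:=\sum_iOg_i$. By the theorem on elementary divisors, there are an $O$-basis $b_1,\ldots,b_{271}$ of the lattice spanned by the monomials and $c_i\in\Kb^*$, with $w(c_1)\leq\cdots\leq w(c_{271})$, such that the $c_ib_i$ form a basis of~$\Gamma$. These properties persist when an $O$-linear combination of $b_1,\ldots,b_{i-1}$ is added to $b_i$. We may thus arrange that the $\nu(b_i)$ are mutually distinct. Then $\nu(\prod_ib_i)=(1869,2154)$, and the second step gives
$$\textstyle-w(\delta)=-\sum_iw(c_i)\leq\sum_i\tw(b_i)\leq\tw(\prod_ib_i)\leq2154\,A(w)\,.$$
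As $2154<8\cdot271$, the proof is complete.
\end{proof}

We write $w(s):=\min_iw(s_i)$.

\begin{prop}[Semipositivity]\label{semipos}
Assume $(*)$. Let $\calW$ be a set of divisorial valuations of $F'/k$, all non-trivial on $K'$, with weights $n_w>0$. Suppose that\smallskip

\noindent
{\rm i)} $A(w)=0$ for almost all $w\in\calW$, and each element of $F'^*$ is a unit for almost all $w\in\calW$,\smallskip

\noindent
{\rm ii)} $\sum_wn_ww(c)=0$, for every $c\in K'^*$.\smallskip

\noindent
Then
$$\frac1\mu\sum_{w\in\calW}n_ww(s)\leq\frac{71}{72}\sum_{w\in\calW}n_wA(w)\,.$$
\end{prop}

\begin{proof}
Put $M:=\sum_wn_ww(s)$ and $A:=\sum_wn_wA(w)$. We consider bases $g=(g_i)$ of $\Vb_{\!9}$ that have their coefficients in the perfect closure of $K'$. For such a basis, put
$$\sigma(g):=\sum_{w\in\calW}n_w\min_i\tw(g_i)\,.$$
The sum is finite. Indeed, for almost all $w$, the expansion into monomials gives $\tw(g_i)\geq0$, while $\tw(g_i)\leq w(g_i)=0$, since a power of $g_i$ lies in $F'$. Condition~ii) extends to the perfect closure, so Lemma~\ref{basis} shows that $\sigma:=\sup_g\sigma(g)\leq8A$.

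Choose a large power $q\equiv1\pmod9$ of $p$, and let $m=2l$ be the smallest multiple of $18$ such that $m\mu\geq\frac87q$. Then $3\mu^2l(l+1)=\frac{48}{49}q^2+O(q)<q^2$, and $n=10q-1-m\mu$ is a positive multiple of~$9$. By Lemma~\ref{surj}, the elements
$$\psi(s_{i_1}\cdots s_{i_m}\,g_{j_1}\cdots g_{j_{n/9}})$$
span $\Vb_{\!9}$. Their coefficients again lie in the perfect closure. Select a basis among them and apply Lemma~\ref{psiineq}. This yields $q\sigma\geq mM+\frac n9\sigma(g)-(q-1)A$. Passing to the supremum over $g$, we obtain
$$mM\leq(q-1)A+\frac{m\mu-q+1}9\,\sigma\leq\frac{8m\mu+q-1}9\,A\,.$$
Since $A\geq0$, it follows that $M/\mu\leq(\frac89+\frac7{72})A=\frac{71}{72}A$.
\end{proof}

\subsection{The discriminant character and the proof of the criterion}

\begin{theo}\label{crit}
Let $k$ be an algebraically closed field of characteristic zero or $p\geq7$, $B$ a smooth projective surface over $k$, and $Z$ an admissible sextic del Pezzo surface over $K=k(B)$. Let $d\in K^*$ be a discriminant of $L_Z$ and $\Delta$ the sum of the curves along which $d$ has odd order.

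Suppose that $\Delta$ has multiplicity at most $144$ at every point and that a positive multiple of $144K_B+\Delta$ is linearly equivalent to an effective divisor. Then $F:=K(Z)$ is not purely transcendental over $k$.
\end{theo}

\begin{proof}
{\em First step.} Generalities.

\noindent
Assume that $F=k(y_1,\ldots,y_4)=k(\Pb^4)$. Choose $Z$, $\mu$, and $s_0,\ldots,s_4$ as in Lemma~\ref{untwist}. After a linear change of coordinates on $\Pb^4_k$, the zero scheme of $s_0$ and $s_1$ is finite, of degree $6\mu^2$. Each of its closed points has even degree, and hence even separable degree. So each geometric point has a conjugate different from itself, which shows~$(*)$.

From now on, we use only the equality $F=k(s_1/s_0,\ldots,s_4/s_0)$, condition $(*)$, the bound on the order of $\frakb$, and the assumptions on~$\Delta$. Admissibility is no longer needed.\smallskip

\noindent
{\em Second step.} We may assume that the characteristic is $p\geq7$.

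\noindent
In characteristic zero, spread out over a finitely generated subring of $k$ the surface $B$, a smooth model of $Z$ over a dense open subset of $B$, the sections $s_i$, the birational map to $\Pb^4$, and the function $d$. The order of $\frakb$ is at most $\mu$ at every geometric point. I.e., the $\mu$-jets of the $s_i$ have no common zero. This property and $(*)$ are constructible, so they hold on all fibres of the model, after shrinking.

Similarly, after localising the ring, $\Delta$ has geometrically reduced fibres of multiplicity at most $144$. The congruence $\dv d\equiv\Delta\pmod2$ and the effectivity of a multiple of $144K_B+\Delta$ hold fibrewise, too. Now pass to a geometric fibre of characteristic $p\geq7$.\smallskip

\noindent
{\em Third step.} The volume form.

\noindent
We use the notation of Subsection~\ref{setting} and fix a non-zero rational $2$-form $\eta$ on~$B$. The extension $F'/F$ is Galois with group $\Gal(K'/K)$, and is tame at every valuation. An element of this group sends $x$ and $y$ to monomials with coefficients in $K'^*$. As $\eta\wedge dc=0$ for $c\in K'$, it multiplies $\eta\wedge\omega$ by the determinant of its action on the lattice of exponents.

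This determinant is $(-1)$ exactly for the reflections of the hexagon, which are the symmetries that induce an odd permutation of $C_1,C_2,C_3$. Therefore,
$$\Omega:=\sqrt d\;\eta\wedge\omega$$
is a $4$-form of $F/k$.

Let $w=\ord_w$ run through the valuations of $F$ given by the prime divisors of $\Pb^4$, and write $\deg w$ for the degree of the divisor. Then
\begin{equation}\label{degrees}
\sum_w\deg w\cdot\ord_w\Omega=-5\,,\qquad\sum_w\deg w\cdot w(s)=-1\,,
\end{equation}
and $\sum_w\deg w\cdot w(c)=0$ for $c\in F^*$. We call $w$ {\em horizontal\/} if it is trivial on $K$, and {\em vertical\/} otherwise.\smallskip

\noindent
{\em Fourth step.} For horizontal $w$, one has $\ord_w\Omega\geq w(s)/\mu$.

\noindent
On a smooth model of $Z$ over a small open subset of $B$, the divisor of $\Omega$ is $-\partial$. Thus, $\ord_w\Omega=k_w-w(\partial)$, for $k_w$ the discrepancy of $w$ over $Z$. On the other hand, $w(s)=w(\frakb)-\mu w(\partial)$. If $w$ is a curve on $Z$ then $k_w=w(\frakb)=0$. If it is exceptional then Lemma~\ref{discr} applies.\smallskip

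\noindent
{\em Fifth step.} The vertical divisors.

\noindent
For vertical $w$, write $w|K=e\cdot v$, where $v=\ord_v$ and $e\geq1$ is an integer. By tameness, every prolongation $w'$ of $w$ to $F'$ has the same relative log discrepancy
\begin{equation}\label{Aw}
\textstyle A_w=\ord_w\Omega+1-\frac12w(d)-e\,(\ord_v\eta+1)\,.
\end{equation}
Together with Lemma~\ref{psiineq}, this shows that
\begin{equation}\label{parity}
\textstyle A_w\geq0\quad\text{and}\quad A_w\equiv\frac12e\,v(d)\pmod\bbZ\,.
\end{equation}
Almost every vertical $w$ is the preimage of a curve of $B$ in the smooth model above, and then $e=1$ and $A_w=0$.

Let $\calW$ be the set of all prolongations of the vertical $w$, the weight $\deg w$ being shared equally among those of $w$. Condition~ii) of Proposition~\ref{semipos} follows from the product formula on $\Pb^4$, applied to $\N_{K'/K}(c)$. Hence,
$$\frac1\mu\sum_{w\text{ vert.}}\deg w\cdot w(s)\leq\frac{71}{72}\sum_{w\text{ vert.}}\deg w\cdot A_w\,.$$
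Combine this with (\ref{degrees}), (\ref{Aw}), and the fourth step. The terms $\deg w\cdot w(d)$ add up to zero, so
\begin{align*}
-5&\geq\frac1\mu\Big(-1-\sum_{w\text{ vert.}}\deg w\cdot w(s)\Big)+\sum_{w\text{ vert.}}\deg w\cdot(A_w+e-1+e\ord_v\eta)\\
&\geq-1+\sum_{w\text{ vert.}}\deg w\cdot\Big(\frac{A_w}{72}+e-1+e\ord_v\eta\Big)\,.
\end{align*}

\noindent
{\em Sixth step.} Conclusion.

\noindent
One has $\ord_v\eta=k_v+v(\dv\eta)$, for $k_v$ the discrepancy of $v$ over $B$. We claim that
$$\frac{A_w}{72}+e-1+ek_v\geq\frac{e\,v(\Delta)}{144}\,.$$
If $v$ is exceptional over $B$ then this follows from Lemma~\ref{discr}. If $v$ is a curve not contained in $\Delta$ then there is nothing to prove. So let $v$ be a component of $\Delta$. For $e\geq2$, it suffices to note that $e-1\geq e/2$. For $e=1$, the congruence (\ref{parity}) forces $A_w\geq\frac12$. This proves the claim.

Consequently, $D:=144\dv\eta+\Delta$ satisfies $\sum_{w\text{ vert.}}\deg w\cdot e\,v(D)<0$. But this sum is linear in the divisor $D$, vanishes on principal divisors, and is non-negative on effective ones. We have reached a contradiction.
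\end{proof}

\begin{rem}
We have not tried to optimise the constant $144$. What matters is that it depends neither on $\mu$ nor on the characteristic.
\end{rem}

\section{The fourfolds}

\subsection{Sextic del Pezzo surfaces attached to a $2$-descent class}\leavevmode

\noindent
Let $K$ be a field of characteristic $\neq2,3$, $L/K$ a cubic field extension, $a\in K^*$, and $b\in L^*$ of norm one. Write $K_2:=K[T]/(T^2-a)$, with conjugation $\xi\mapsto\bar\xi$. The equations
\begin{equation}\label{torsor}
\xi\bar\xi=b\,,\qquad\N_{L\otimes K_2/K_2}(\xi)=1\,,
\end{equation}
for $\xi\in L\otimes_KK_2$, define a torsor $U$ under a two-dimensional $K$-torus. Let $Z(a,b)$ be its closure in the Weil restriction of the conic $X_0^2-aX_1^2=bX_2^2$ from $L$ to~$K$. Geometrically, this is the closure of $\{\xi_1\xi_2\xi_3=1\}$ in $(\Pb^1)^3$. So it is a sextic del Pezzo surface, the conic bundles of which are the three projections. In particular, $L_{Z(a,b)}\cong L$.

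\begin{lem}\label{dichotomy}
If the quaternion algebra $(a,b)_L$ is split then $Z(a,b)$ is $K$-rational. Otherwise, every closed point of $Z(a,b)$ has even degree.
\end{lem}

\begin{proof}
Suppose that $b=\xi_0\bar\xi_0$. The norm $n\in K_2$ of $\xi_0$ satisfies $n\bar n=1$. Hence, $\xi:=\xi_0^2/(n\bar\xi_0)$ is a solution of (\ref{torsor}). So $U$ is a two-dimensional torus, and these are rational \cite[\S4.9]{Vo}.

On the other hand, a point over an extension $K_1/K$ of odd degree yields a point of the conic over $L\otimes_KK_1$. One factor of this algebra has odd degree over $L$, so $(a,b)_L$ is split.
\end{proof}

Now let $k$ be a field of characteristic $\neq2,3$, let
$$E\colon y^2=f(x)=(x-e_1)(x-e_2)(x-e_3)$$
be an elliptic curve with $e_i\in k$, and put $T_i:=(e_i,0)$. For $D\in k(u)^*$, consider the twist $E^D\colon Dy^2=f(x)$ over $k(u)$. We identify $E^D[2]$ with $E[2]$.

\begin{facs}\label{descent}
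{\rm a)} The Kummer map
$$\delta\colon E^D(k(u))/2\longrightarrow k(u)^*\!/(k(u)^*)^2\otimes E[2]$$
is injective and commutes with $\End_k(E)$. If $P\notin E[2]$ then $\delta(P)=\sum_i[x(P)-e_i]\otimes T_i$. Moreover, $\delta(T_l)=[D(e_l-e_j)]\otimes T_i+[D(e_l-e_i)]\otimes T_j$, for $\{i,j,l\}=\{1,2,3\}$. The image of $\delta$ is unramified at every place of $k(u)/k$ at which $D$ has even order.\smallskip

\noindent
{\rm b)} For $a\in k(u)^*$, the algebra $\big(a,\frac{x-e_1}{x-e_2}\big)$ is split over the function field of $E^D$ if and only if $[a]\otimes T_3$ lies in the image of~$\delta$.\smallskip

\noindent
{\rm c)} Let $k$ be algebraically closed, $D$ a non-square, and $J$ the Jacobian of the curve $y^2=D(u)$. Then $E^D(k(u))/E[2]\cong\Hom(J,E)$.
\end{facs}

\begin{proof}
a) This is the usual complete $2$-descent \cite[\S X.1]{Si}.\smallskip

\noindent
b) The square root of $\frac{x-e_1}{x-e_2}$ defines the \'etale double cover of $E^D$ that belongs to $T_3$ and is split over the origin. So the algebra is unramified on $E^D$ and trivial at the origin. The Hochschild--Serre spectral sequence identifies the group of such Brauer classes with $H^1(k(u),E^D)$, and sends our cup product to the image of $[a]\otimes T_3\in H^1(k(u),E[2])$ \cite[Theorem~4.1.1]{Sk}. Now use the Kummer sequence and the fact that the Brauer group of $E^D$ injects into that of its function field.\smallskip

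\noindent
c) The points of $E^D$ over $k(u)$ are the morphisms from the curve $y^2=D(u)$ to $E$ that commute with $y\mapsto-y$.
\end{proof}

\begin{cons}\label{constr}
Suppose that the characteristic of $k$ is not $2$, $3$, $5$, or $73$, and that $j(E)\neq0$. Let $D\in k[u]$ be separable, of degree at least six, and such that $D(0)\neq0$. Let $a\in k[u]$ be non-zero. Put
$$G:=D(v^{25})\,,\quad\varphi:=z^{73}-1\,,\quad K:=k(v,z)\,,\quad L:=K[x]/(f(x)-G\varphi^2)\,.$$
Then $L$ is a field, as a root in $K$ would give a non-constant map from the $z$-line over $k(v)$ to an elliptic curve. Each $x-e_i$ has norm $G\varphi^2$, so $b:=\frac{x-e_1}{x-e_2}$ has norm one.

We denote by $U(E,D,a)$ the fourfold given by (\ref{torsor}), for $a(v^{25})$ and $b$, over the open subset of the $(v,z)$-plane where $a(v^{25})$, $G\varphi$, and the discriminant of the cubic are invertible. It is smooth and geometrically integral, and its formation commutes with extension of $k$ and with specialisation of the coefficients.
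\end{cons}

\begin{prop}\label{main}
{\rm a)} If $[a]\otimes T_3$ lies in $\delta(E^D(k(u)))$ then $U(E,D,a)$ is rational over~$k$.\smallskip

\noindent
{\rm b)} If $k$ is algebraically closed then the converse holds, too.
\end{prop}

\begin{proof}
Via $u=v^{25}$ and $y=\varphi$, the field $L$ is an extension of odd degree $25\cdot73$ of the function field of $E^D$. By Fact~\ref{descent}.b), the algebra $(a,b)_L$ is therefore split exactly when $[a]\otimes T_3$ lies in the image of $\delta$. In view of Lemma~\ref{dichotomy}, this proves a). For b), it remains to check the assumptions of Theorem~\ref{crit} on $\Delta$.

Take $B=\Pb^1\times\Pb^1$. The discriminant is $d=-27(G\varphi^2-c_1)(G\varphi^2-c_2)$, for $c_1,c_2$ the critical values of $f$. They are non-zero, and distinct since $j(E)\neq0$. The poles of $d$ have even order. Its zeros form two curves $\Delta_1,\Delta_2$ of bidegree $(\deg G,146)$, which contain neither of the lines at infinity. Note that $G$ and $\varphi$ are separable.

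In the affine plane, $\Delta_1$ and $\Delta_2$ are disjoint, and $G\varphi$ does not vanish on them. They can be singular only where $G'=\varphi'=0$, so they are reduced. Restriction to a line $v=\text{const}$ shows that their multiplicities are at most $73$. At infinity, there are the points with $z=\infty$ and $G=0$, where each $\Delta_i$ is smooth, and those with $v=\infty$ and $\varphi=0$, where each has multiplicity two.

Hence, $\Delta=\Delta_1+\Delta_2$ has multiplicity at most $73$ everywhere. Finally, $144K_B+\Delta$ has bidegree $(2\deg G-288,4)$, and $\deg G\geq150$.
\end{proof}

\begin{rem}\label{indep}
Let $k$ be algebraically closed, so that $\delta(T)=[D]\otimes T$ for $T\in E[2]$. Let $P_0\in E^D(k(u))$ be a point such that the three classes $p_i:=[x(P_0)-e_i]$ are linearly independent. Then $[D]=p_1+p_2+p_3$ and, for $M\in\End(E[2])$,
$$\textstyle M\delta(P_0)+\delta(T)=\sum_ip_i\otimes(MT_i+T)\,.$$
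As $T_1+T_2+T_3=0$, this element determines both $T$ and $M$.
\end{rem}

\subsection{Rationality and supersingularity}

\begin{theo}\label{ss}
There are a non-zero polynomial $\Phi\in\bbZ[t]$ and a smooth projective family $\calX\to S:=\Spec\bbZ[t,1/\Phi]$ of geometrically integral fourfolds such that the fibre over a geometric point is rational if and only if
$$E_t\colon y^2=x(x-1)(x+t^2)$$
is supersingular at that point. In particular, the geometric fibres in characteristic zero are irrational.
\end{theo}

\begin{proof}
{\em First step.} The family.

\noindent
Put $(e_1,e_2,e_3):=(1,-t^2,0)$, as well as
$$D:=(u^2-1)(u^2-t^4)(u^2-t^2)\quad\text{and}\quad a:=(u-1)(u-t)\,.$$
Construction~\ref{constr} applies whenever $\Phi_0:=2\cdot3\cdot5\cdot73\cdot t(t^4-1)(t^4+t^2+1)$ is invertible. By Hironaka's theorem, $U(E_t,D,a)$ has a smooth projective compactification over $\bbQ(t)$. It spreads out to a family $\calX\to S$, for some multiple $\Phi$ of $\Phi_0$, each fibre of which contains the corresponding $U(E_t,D,a)$ as a dense open subset.

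Let $k$ be algebraically closed, $t\in k$ such that $\Phi(t)\neq0$, and $E:=E_t$. According to Proposition~\ref{main}, we have to show that $[a]\otimes T_3$ is in the image of $\delta$ exactly when $E$ is supersingular.\smallskip

\noindent
{\em Second step.} Two points.

\noindent
Put $x_0(u):=(t^2-u^2)/(t^2-1)$ and $x_1(u):=x_0(t^2/u)$. Then the classes $p_i:=[x_0-e_i]$ are
$$p_1=[u^2-1]\,,\quad p_2=[u^2-t^4]\,,\quad p_3=[u^2-t^2]\,,$$
so Remark~\ref{indep} applies. Up to constants, $f(x_0)=D$ and $f(x_1)=D/u^6$. This yields points $P_0,P_1\in E^D(k(u))$ with abscissae $x_0,x_1$. One has $\delta(P_1)=\tau\delta(P_0)$, for $\tau$ the involution of $E[2]$ that interchanges $T_1$ and $T_2$.

The substitution $\iota\colon u\mapsto-u$ acts on $E^D(k(u))$. It fixes $P_0$ and sends $P_1$ to $-P_1$. Furthermore, $k(u^2)=k(x_0)=k(x_1)$. Thus, the points on which $\iota$ acts as $(-1)^i$ are those of the twist $f(x_i)y^2=f(x)$ over $k(x_i)$. By Fact~\ref{descent}.c), they form the group $\End(E)P_i\oplus E[2]$.\smallskip

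\noindent
{\em Third step.} If $[a]\otimes T_3=\delta(P)$ then $E$ is supersingular.

\noindent
Write $P+\iota P=\phi_0P_0+T$ and $P-\iota P=\phi_1P_1+T'$. The image of either point under $\delta$ is
$$[a(u)a(-u)]\otimes T_3=(p_1+p_3)\otimes T_3=M\delta(P_0)\,,$$
where $MT_1=MT_3=T_3$ and $MT_2=0$. By Remark~\ref{indep}, the endomorphisms $\phi_0$ and $\phi_1$ act on $E[2]$ as $M$ and $M\tau$. These two maps are distinct and have the same image $\{0,T_3\}$, so $1$, $M$, and $M\tau$ are linearly independent. Hence, $\End(E)$ has rank at least three, which means that $E$ is supersingular.\smallskip

\noindent
{\em Fourth step.} The converse.

\noindent
If $E$ is supersingular then $E^D(k(u))$ has rank eight, by the second step. The image of $\delta$ therefore has dimension ten. It is contained in $Q\otimes E[2]$, for $Q$ the group of classes of products of an even number of linear factors of $D$. As $\dim Q=5$, the image is all of $Q\otimes E[2]$. Finally, $[a]\in Q$.
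\end{proof}

\begin{coro}\label{sscor}
{\rm a)} For all but finitely many $t\in\bbQ$, the fourfold $\calX_t$ is irrational over $\bbC$, and $\Pi_\geom(\calX_t)$ is infinite and of density zero.\smallskip

\noindent
{\rm b)} For all but finitely many $p$, the set of points of $S(\overline\bbF_p)$ having a rational fibre is finite and non-empty.
\end{coro}

\begin{proof}
a) Exclude the zeros of $\Phi$ and the finitely many $t\in\bbQ$ for which $E_t$ has complex multiplication. Up to a finite set, $\Pi_\geom(\calX_t)$ consists of the supersingular primes of $E_t$. There are infinitely many, due to N.~Elkies \cite{El}, and they have density zero, due to J.-P.~Serre \cite{Se}.\smallskip

\noindent
b) The Legendre family has exactly $(p-1)/2$ supersingular parameters \cite[Theorem~V.4.1]{Si}. They yield $p-1$ values of $t$. For large $p$, these cannot all be zeros of~$\Phi$.
\end{proof}

\subsection{Rational reduction at almost every prime}

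\begin{theo}\label{cofinite}
There is a smooth, projective, geometrically integral fourfold $X$ over $\bbQ$ such that $X_\bbC$ is irrational, while $X_{\bbF_p}$ is rational over $\bbF_p$ for all but finitely many primes $p$.
\end{theo}

\begin{proof}
{\em First step.} The fourfold.

\noindent
Take $(e_1,e_2,e_3):=(9,0,-16)$. The curve $E$ has multiplicative reduction at $5$, and hence no complex multiplication. For $\{i,j,l\}=\{1,2,3\}$, put
$$\ell_l(x):=\Big(\frac1{e_i-e_l}+\frac1{e_j-e_l}\Big)(x-e_l)-1\quad\text{and}\quad g_l(x):=e_l+\frac{x-e_l}{\ell_l(x)}\,.$$
A direct calculation shows that
\begin{equation}\label{moebius}
g_l(x)-e_j=-\frac{e_j-e_l}{e_i-e_l}\cdot\frac{x-e_i}{\ell_l(x)}\quad\text{and}\quad f(g_l(x))=\frac{f(x)}{\ell_l(x)^3}\,.
\end{equation}
In our case, $\ell_1=(81-34x)/15^2$ and $\ell_3=(256+41x)/20^2$. For an indeterminate $x_0$, the field
$$\bbQ\big(x_0,\sqrt{81-34x_0},\sqrt{256+41x_0}\big)$$
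is the function field of the conic $41Y_1^2+34Y_2^2=12025$, which contains the point $(9,16)$. So it is a rational function field $\bbQ(u)$. The map $x_0$ of degree four is unramified over the $e_i$ and has only double poles. Choose $u$ such that $0$ and $\infty$ do not lie over any $e_i$. Then $[f(x_0)]=[D]$, for a separable polynomial $D\in\bbQ[u]$ of degree twelve with $D(0)\neq0$. Finally, choose $a\in\bbQ[u]$ such that
$$[a]=[x_0(x_0+16)]\,.$$
We let $X$ be a smooth projective compactification of $U(E,D,a)$.\smallskip

\noindent
{\em Second step.} Three points.

\noindent
By (\ref{moebius}), there are points $P_0,P_1,P_3\in E^D(\bbQ(u))$ with abscissae $x_0$, $g_1(x_0)$, and $g_3(x_0)$. Let $\tau_l$ be the involution of $E[2]$ that fixes $T_l$. For $l=1,3$, the quotient $(e_j-e_l)/(e_i-e_l)$ is a square, so (\ref{moebius}) yields
\begin{equation}\label{deltas}
\delta(P_l)=\tau_l\delta(P_0)+[-1]\otimes T_l\,.
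\end{equation}
The elements $1,\tau_1,\tau_3$ form a basis of the space $\mathfrak{sl}_2\subset\End(E[2])$ of the endomorphisms of trace zero. On the other hand,
$$[a]\otimes T_3=M_0\,\delta(P_0)\,,\quad\text{where }M_0T_1=0\text{ and }M_0T_2=M_0T_3=T_3\,.$$
The trace of $M_0$ is equal to $1$.\smallskip

\noindent
{\em Third step.} $X_\bbC$ is irrational.

\noindent
Decompose $E^D(\bbC(u))\otimes\bbQ$ under $\Gal(\bbC(u)/\bbC(x_0))$, using the model $f(x_0)y^2=f(x)$. By Fact~\ref{descent}.c), the four eigenspaces are $\Hom(J,E)\otimes\bbQ$, for $J$ the Jacobians of
$$y^2=f\,,\quad y^2=f\ell_1\,,\quad y^2=f\ell_3\,,\quad\text{and}\quad y^2=f\ell_1\ell_3\,.$$
The first three curves have genus one, so each contributes at most $1$ to the rank.

The last one has good reduction at $7$, where it geometrically becomes $y^2=x(x^4+x^2+1)$. In the cube of the right hand side, the coefficients of $x^6$ and $x^{12}$ vanish, while those of $x^5$ and $x^{13}$ are equal to $3$. Thus, the Hasse--Witt matrix is invertible and the reduction is ordinary. But $E$ reduces to $y^2=x^3-4x$, which is supersingular modulo $7$. Hence, $\Hom(J,E)=0$.

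It follows that the image of $\delta$ over $\bbC$ has dimension at most five. The classes $[x_0-e_i]$ are independent, as these functions have simple and mutually distinct zeros. By (\ref{deltas}) and Remark~\ref{indep}, the image is therefore exactly $\mathfrak{sl}_2\,\delta(P_0)\oplus\delta(E[2])$, and it does not contain $M_0\delta(P_0)$. Proposition~\ref{main}.b) gives the claim.\smallskip

\noindent
{\em Fourth step.} The reductions.

\noindent
Exclude finitely many primes, so that all the data above have good reduction and $X_{\bbF_p}$ is birational to $U(E,D,a)_{\bbF_p}$. By Proposition~\ref{main}.a), we need to show that $M_0\delta(P_0)\in\delta(E^D(\bbF_p(u)))$. Let $\pi\in\End_{\bbF_p}(E)$ be the Frobenius endomorphism.

Suppose first that $p\equiv1\pmod4$. Then the term $[-1]\otimes T_l$ in (\ref{deltas}) vanishes. As $\pi\notin\bbZ$, there is some $\phi\in\End_{\bbF_p}(E)$ outside $\bbZ+2\End_{\bbF_p}(E)$. It does not act on $E[2]$ as a scalar, since an endomorphism that kills $E[2]$ is divisible by $2$. The orthogonal complement of $\mathfrak{sl}_2$ under the trace form consists of the scalars. Hence, $\phi\,\mathfrak{sl}_2\not\subset\mathfrak{sl}_2$ and
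$$\mathfrak{sl}_2+\phi\,\mathfrak{sl}_2=\End(E[2])\,.$$
The image of $\delta$ thus contains $M\delta(P_0)$ for every $M$.

Now let $p\equiv3\pmod4$. Since $E[2]$ is rational, $\phi:=(\pi-1)/2$ is an endomorphism. For $T=2T'\in E[2]$, the point $\phi(T)=\pi T'-T'$ is the value at the Frobenius of the Kummer class of $T\in E(\bbF_p)$. By the formula in Fact~\ref{descent}.a), applied with $D=1$, this class is trivial for $T_1$ and equal to $[-1]\otimes T_3$ for $T_3$. Therefore, $\phi$ acts on $E[2]$ as $M_0$, and $M_0\delta(P_0)=\delta(\phi P_0)$.
\end{proof}

\end{document}
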